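\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\loc}{\mathrm{loc}}

\title[Arnold diffusion in 3D sub-Riemannian geometry]{On Arnold diffusion for sub-Riemannian geodesics in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Along a geodesic of a three-dimensional contact sub-Riemannian manifold, the momentum $h$ in the Reeb direction is an adiabatic invariant to all orders. We prove that it need not stay bounded. On every closed contact three-manifold, a $C^\infty$-generic metric has geodesics along which $h$ visits any prescribed sequence of large values, up to a bounded error. In particular, it has a unit speed geodesic $\zeta$ such that $h\to+\infty$ and
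\[
\lim_{t\to+\infty}d_{SR}(\zeta(t),\zeta(t+T))=0\qquad\text{for every }T>0 .
\]
If the Reeb flow has positive entropy, such geodesics are created by an arbitrarily small change of the metric, supported in one small ball, that leaves the Reeb flow unchanged.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The geodesic flow of a closed Riemannian manifold acts on a compact space. Accordingly there is $\eps_0>0$ such that every unit speed geodesic satisfies
\begin{equation}\label{eq:inj}
d(\zeta(t),\zeta(t+\eps))=\eps\qquad\text{for all }t\in\R,\ 0\le\eps\le\eps_0 .
\end{equation}

On a three-dimensional contact sub-Riemannian manifold, Barilari and Kohli \cite{BK} associate two functions with a unit speed horizontal curve: its characteristic deviation $h_\zeta=g(\nabla_{\dot\zeta}\dot\zeta,J\dot\zeta)$ and its geodesic curvature $k_\zeta=\dot h_\zeta-\eta(\dot\zeta)$. Here $\nabla$ is the Tanno connection, and $\eta$ is a trace-free quadratic form that vanishes exactly when the Reeb field is Killing. They show that $k_\zeta$ is the leading obstruction to \eqref{eq:inj} as $\eps\to0$. Geodesics are the solutions of
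\begin{equation}\label{eq:geo}
\dot h_\zeta=\eta(\dot\zeta).
\end{equation}
A geodesic with large deviation $h$ stops minimizing after a time close to $2\pi/|h|$, see \cite{Ag}. The initial value of $h$ is arbitrary, so no $\eps_0$ serves all geodesics, even on a closed manifold. One may still ask whether each geodesic has its own $\eps_0$, that is, whether every solution of \eqref{eq:geo} has bounded deviation.

The available evidence points towards a positive answer. The deviation is constant if $\eta=0$, and it is bounded in the standard example with Anosov Reeb flow (Remark~\ref{r:sl2}). For any metric, the normal forms of Melrose \cite{Me} and of Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT18,CHT21} show that a geodesic with large $h$ is a thin helix around a Reeb orbit. They also show that $h$ is nearly conserved for longer than any power of $h$. To our knowledge, the behaviour for infinite time has not been determined.

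We prove that the answer is negative for a generic metric on every closed contact three-manifold.

\subsection{Statements of the results}
Let $M$ be a closed connected three-manifold with an oriented contact distribution $\Delta$. Let $\mathscr M$ be the space of smooth metrics on $\Delta$, with the $C^\infty$ topology. Geodesics are parametrized by arc length.

\begin{de}\label{d:diff}
A metric is \emph{diffusive} if there are $h_*,C>0$ with the following property. For every sequence $b_0,b_1,\ldots\ge h_*$ there are a geodesic $\zeta$ and times $t_0<t_1<\cdots\to\infty$ such that $|h_\zeta(t_i)-b_i|\le C$ and
\[
\min(b_i,b_{i+1})-C\le h_\zeta(t)\le\max(b_i,b_{i+1})+C\qquad\text{for }t\in[t_i,t_{i+1}].
\]
\end{de}

\begin{theo}\label{t:main}
Diffusive metrics form a residual subset of $\mathscr M$. In particular, a generic metric has geodesics with $h_\zeta(t)\to+\infty$, and geodesics with $\liminf|h_\zeta|<\infty$ and $\limsup h_\zeta=+\infty$ as $t\to+\infty$.
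\end{theo}

The theorem has a purely metric consequence.

\begin{cor}\label{c:metric}
A generic metric in $\mathscr M$ has a geodesic $\zeta$ such that, for every $T>0$,
\[
\lim_{t\to+\infty}d_{SR}(\zeta(t),\zeta(t+T))=0 .
\]
\end{cor}

Thus a single geodesic violates \eqref{eq:inj} for every $\eps_0$. The perturbation needed to produce it can be localized, and can be chosen to keep the Reeb flow fixed.

\begin{theo}\label{t:local}
Suppose that the Reeb flow of $g_0$ has a hyperbolic closed orbit with a transverse homoclinic orbit, and let $B_0$ be an open set that meets the latter. Consider the space of metrics that have the same Reeb field as $g_0$ and equal $g_0$ outside $B_0$. Diffusive metrics are residual in this space.
\end{theo}

Such orbits exist whenever the Reeb flow has positive topological entropy. If it is Anosov, then $B_0$ can be any ball.

The next statement limits what can happen for an arbitrary metric. Its first part is essentially contained in \cite{CHT21}.

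\begin{prop}\label{p:slow}
Let $g\in\mathscr M$. Every geodesic satisfies $h_\zeta(t)=O(t^\delta)$ as $t\to+\infty$, for every $\delta>0$. Almost every orbit of the geodesic flow is recurrent, although the Liouville volume is infinite. In particular, the geodesics with $|h_\zeta|\to\infty$ form a null set.
\end{prop}

\begin{rem}\label{r:sl2}
Genericity cannot be dropped from Theorems \ref{t:main} and \ref{t:local}. On a compact quotient of $SL_2(\R)$, take an invariant orthonormal frame with $[X_1,X_2]=X_0$, $[X_1,X_0]=X_2$ and $[X_2,X_0]=X_1$. The Reeb flow is Anosov. Writing $\dot\zeta=\cos\theta\,X_1+\sin\theta\,X_2$, geodesics satisfy $\dot\theta=h$ and $\dot h=\sin2\theta$. Hence $h^2+\cos2\theta$ is conserved.
\end{rem}

We obtain no lower bound for the speed of diffusion, and we do not treat the real-analytic topology.

\subsection{Strategy of the proof of Theorem~\ref{t:main}}
The proof has four steps.
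\begin{itemize}
\item[(a)] For large $h$, the geodesic flow is close to the product of the Reeb flow with a fast rotation.
\item[(b)] Generically the Reeb flow has a transverse homoclinic orbit. This produces a sequence of invariant tori $\mathcal T_k$ going to infinity and, near each of them, two area-preserving maps $F,S$ of an annulus.
\item[(c)] Geodesics pass from $\mathcal T_k$ to $\mathcal T_{k\pm1}$ unless $F$ and $S$ have a common invariant graph.
\item[(d)] All these graphs are destroyed by a small change of the metric in one ball.
\end{itemize}

This is a case of Arnold diffusion \cite{Ar}, and the scheme has a long history. The scattering map $S$ is due to Delshams, de la Llave and Seara \cite{DLS00,DLS08}; see \cite{DLS00} and \cite{BT} for Mather's problem on forced geodesic flows. Step (c) adapts ideas of Moeckel \cite{Mo}, Le Calvez \cite{LC}, Gelfreich and Turaev \cite{GT}, and Gidea, de la Llave and Seara \cite{GLS}. The idea of parametrizing invariant curves by area and counting dimensions goes back to Cheng and Yan \cite{CY}.

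The closest earlier result is that of Clarke and Turaev \cite{CT}. Assuming a transverse homoclinic geodesic on the boundary, they find billiard trajectories asymptotic to the boundary of a generic analytic convex body. Diffusion of charged particles in a specific family of magnetic fields is proved in \cite{LP}.

General genericity theorems such as that of \cite{GT} do not apply here, because they allow arbitrary symplectic perturbations. A sub-Riemannian Hamiltonian depends only on functions on $M$, and a change of the metric acts on all values of $h$ at once. Moreover, the coupling responsible for the drift is smaller than every power of $1/h$. We never compute this coupling. Instead we show that the metric can move any three homoclinic geodesics independently, and that this suffices.

\subsection{Structure of the paper}
Section~\ref{s:prel} fixes notation and states the classical results that we use. Section~\ref{s:ad} contains the normal form and the proof of Proposition~\ref{p:slow}. Steps (b), (c) and (d) occupy Sections \ref{s:hom}, \ref{s:trans} and \ref{s:bar}. Section~\ref{s:proof} concludes. Two lemmas on twist maps are proved in the Appendix.

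\section{Preliminaries}\label{s:prel}

As in \cite{BK}, the contact form $\omega$ of a metric is normalized so that positive orthonormal frames of $\Delta$ satisfy
\[
[X_1,X_2]=X_0+c^1X_1+c^2X_2,
\]
where $X_0$ is the Reeb field. Thus $\omega$ and $X_0$ are determined by the area form of $g$, and conversely. The metric $fg$ has contact form $f\omega$. We write $J$ for the rotation of $\Delta$ by $\pi/2$, and $\T=\R/\mathbb Z$.

\subsection{Hamiltonian description}
Geodesics are the projections of the Hamiltonian trajectories on the unit level $\Sigma\subset T^*M$, see \cite{ABB}. Let $SM\subset\Delta$ be the unit circle bundle. We identify $\Sigma$ with $SM\times\R$ by $(v,h)\mapsto g(v,\cdot)+h\omega$, where $g(v,X_0)=0$. The lift of a geodesic is $(\dot\zeta,h_\zeta)$, see \cite[Section 4]{BK}. So an arc of a geodesic determines its lift, and reversing it changes the sign of $h$.

Write $v=\cos\theta\,X_1+\sin\theta\,X_2$ and $V=\partial_\theta$. The generator of the geodesic flow is
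\begin{equation}\label{eq:G}
G=X+hV+\eta(v)\,\partial_h,\qquad X=\cos\theta\,(X_1+c^1V)+\sin\theta\,(X_2+c^2V).
\end{equation}
The fields $X$ and $V$ do not depend on the frame. Put $X^\perp=[V,X]$, and let $\pi$ denote the projection to $M$. A direct computation gives
\begin{equation}\label{eq:br}
[V,X^\perp]=-X,\qquad \pi_*X^\perp=Jv,\qquad \pi_*[X,X^\perp]=X_0 .
\end{equation}
The Liouville form is $\alpha=g(v,\pi_*\cdot)+h\omega$, and the kernel of $d\alpha$ on $\Sigma$ is spanned by $G$. Hence sliding a loop along orbits does not change $\oint\alpha$. The invariant volume is $d\theta\wedge dh\wedge\omega\wedge d\omega$.

\begin{lem}\label{l:jac}
Let $\mathcal J$ be a solution of the linearized geodesic flow along the lift of $\zeta$. If $\pi_*\mathcal J$ is parallel to $\dot\zeta$ on an interval, then $\mathcal J$ is a multiple of $G$.
\end{lem}
\begin{proof}
On that interval, $\mathcal J=aG+bV+c\,\partial_h$. We have $[G,V]=-X^\perp-(V\eta)\partial_h$ and $[G,\partial_h]=-V$. Projecting the equation $[G,\mathcal J]=0$ to $M$ gives $\dot a\,v-b\,Jv=0$. So $\dot a=b=0$, and the $V$-component of the equation gives $c=0$.
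\end{proof}

\subsection{Results from dynamics}
Besides the theory of normal hyperbolicity, recalled in Section~\ref{s:cyl}, we use the following results.

\smallskip
(R) Among the contact forms defining $\Delta$, those whose Reeb flow has positive topological entropy form a $C^\infty$-open and dense set \cite{CDHR}. By Katok's theorem \cite{Ka} (see \cite{LY} for flows), such a flow has a hyperbolic closed orbit with a transverse homoclinic orbit.

\smallskip
(M) Fix $\beta=(\sqrt5-1)/2$. There is an integer $\ell\ge3$ with the following property \cite{Mos}. Let $F:\T\times[-1,1]\to\T\times\R$ be sufficiently $C^\ell$-close to $(\varphi,I)\mapsto(\varphi+\beta+I,I)$, and suppose that every essential closed curve meets its image. Then $F$ has an invariant $C^1$ graph, close to $\{I=0\}$, on which it is conjugate to the rotation by $\beta$.

\smallskip
(B) Let $F$ be a $C^1$ twist map of a compact annulus that preserves an area form. Let $O$ be an invariant open annular neighbourhood of one boundary circle, equal to the interior of its closure and bounded away from the other circle. Then the frontier of $O$ is an invariant graph. Invariant graphs are Lipschitz, with a constant controlled by the twist and the $C^1$ norms of $F^{\pm1}$. There is at most one invariant graph with a given irrational rotation number. These results are due to Birkhoff and Herman, see \cite{He}.

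\section{The adiabatic invariant}\label{s:ad}

We need a normal form that is global on $M$ and depends locally on the metric. We derive it by Kruskal's method \cite{Kr}; compare \cite{CHT18}.

\subsection{Averaging}
For $h>0$ put $\eps=1/h$. The field
\[
Y=G/h=V+\eps X-\eps^3\eta\,\partial_\eps
\]
extends smoothly across $\{\eps=0\}$. Let $\mathfrak V_j$ consist of $\eps^j$ times the smooth vector fields tangent to $\{\eps=0\}$. Let $\mathfrak F_j$ consist of $\eps^j$ times the forms with smooth coefficients in a coframe of $SM$ completed by $d\eps/\eps$. These orders add under brackets, contractions and Lie derivatives, and $d$ preserves them. A tensor with zero average under the flow of $V$ is recovered from its Lie derivative along $V$ by integration, without loss of order.

\begin{lem}\label{l:nf}
Let $N\ge3$. There is a smooth change of variables near $\{\eps=0\}$, moving $v$ by $O(\eps)$ and $\eps$ by $O(\eps^2)$, after which
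\[
Y\in\bar Y+\mathfrak V_N,\qquad d\alpha\in\bar\Omega+\mathfrak F_N .
\]
Here $\bar Y\in V+\mathfrak V_2$ and $\bar\Omega\in\mathfrak F_{-1}$ are $V$-invariant, and
\[
\bar Y\eps=0,\qquad \pi_*\bar Y=\tfrac12\eps^2\,(X_0+O(\eps)),\qquad \iota_V\bar\Omega=-\tfrac12\,d\eps .
\]
The construction is continuous in $g$. Over a point of $M$, it involves only the values of $g$ within distance $O(\eps)$ of that point.
\end{lem}
\begin{proof}
Pull $Y$ back by the time-one map of $-\eps X^\perp$. By \eqref{eq:br}, the result is
\[
V+\tfrac12\eps^2[X,X^\perp]-\eps^3\eta\,\partial_\eps \mod\mathfrak V_3 .
\]
The time-one map of $W\in\mathfrak V_j$ changes this field by $[W,V]$ modulo $\mathfrak V_{j+1}$. We can therefore replace the Taylor terms of orders $j=2,\dots,N+1$, one after the other, by their averages. The average of $\eta$ is zero. We obtain $Y\in\bar Y+\mathfrak V_{N+2}$, where $\bar Y$ is $V$-invariant and
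\[
\bar Y=V+\tfrac12\eps^2X'\mod\mathfrak V_3
\]
for some $V$-invariant lift $X'$ of $X_0$ to $SM$.

In the new variables, $\alpha\in\eps^{-1}\omega+\mathfrak F_0$. Let $\bar\alpha$ be its average, and put $\bar\Omega=d\bar\alpha$ and $\Omega'=d\alpha-\bar\Omega$. Since $\iota_Yd\alpha=0$, we have $\iota_{\bar Y}d\alpha\in\mathfrak F_{N+1}$. Averaging shows that $\iota_{\bar Y}\bar\Omega$ and $\iota_{\bar Y}\Omega'$ both lie in $\mathfrak F_{N+1}$. As $\Omega'$ is closed,
\[
\mathcal L_V\Omega'=-\mathcal L_{\bar Y-V}\Omega'\mod\mathfrak F_{N+1}.
\]
Since $\Omega'$ has zero average, induction on the order gives $\Omega'\in\mathfrak F_{N+1}$.

The function $\mu=\bar\alpha(V)$ is smooth and $V$-invariant, and $d\mu=-\iota_V\bar\Omega$. Hence $\bar Y\mu=O(\eps^{N+1})$. Moreover, modulo $\mathfrak F_2$,
\[
d\mu=\iota_{\bar Y-V}\bar\Omega=\tfrac12\eps^2\,\iota_{X'}d(\eps^{-1}\omega)=\tfrac12\,d\eps .
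\]
Thus $\mu$ equals a constant $\mu_0$ on $\{\eps=0\}$, and $2(\mu-\mu_0)=\eps+O(\eps^2)$. Take this function as the new $\eps$. The $\eps$-component of $\bar Y$ now lies in $\mathfrak V_N$, and we move it to the remainder.

We have used only differentiation, integration along the fibres of $SM$, and flows that move points by $O(\eps)$. This gives the last two assertions.
\end{proof}

\subsection{Proof of Proposition~\ref{p:slow}}
Let $\tilde h\ge1$ be a smooth function on $\Sigma$ that is invariant under $(v,h)\mapsto(-v,-h)$ and equals the new $1/\eps$ for large $h$. Then $\tilde h=|h|+O(1)$ and $|G\tilde h|\le C\tilde h^{2-N}$. So $\tilde h^{N-1}$ grows at most linearly in time. Since $N$ is arbitrary, this proves the first claim.

Let $f$ be the time-one map of $G$, and put $K_\rho=\{\tilde h\le\rho\}$. The set $K_\rho\setminus f^{-1}K_\rho$ lies in a shell of width $O(\rho^{2-N})$, so its volume tends to zero as $\rho\to\infty$.

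Let $W$ be a bounded measurable set with pairwise disjoint iterates, and take $\rho$ so large that $W\subset K_\rho$. Since $K_\rho$ has finite volume, almost every point of $W$ visits it only finitely often. The map sending such a point to its last visit is injective and preserves volume, and it takes values in $K_\rho\setminus f^{-1}K_\rho$. Letting $\rho\to\infty$ shows that $W$ is null. So $f$ has no wandering set of positive volume, and the usual proof of Poincar\'e's recurrence theorem applies. \qed

\section{Geodesics near a homoclinic Reeb orbit}\label{s:hom}

From here to the end of Section~\ref{s:bar}, we fix $g_0$ and $B_0$ as in Theorem~\ref{t:local}. Denote the closed orbit by $\Gamma$ and the homoclinic orbit by $\Xi$. Let $R$ be the constant multiple of the Reeb field of $g_0$ for which $\Gamma$ has period one.

The metric $g$ ranges over a neighbourhood $\mathscr U$ of $g_0$ in $\mathscr M$. We call a quantity \emph{small} if it tends to zero as $\mathscr U$ shrinks and the level $y$ (later $k$) tends to infinity. Objects are \emph{close} if their distance is small. We will shrink $\mathscr U$ and raise the lowest admissible level finitely many times. Put $r=2\ell$, with $\ell$ as in (M).

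\subsection{Adapted coordinates}
The compact set $\Gamma\cup\Xi$ has a neighbourhood $U$ with the homotopy type of a graph, so $\Delta$ is trivial over $U$. Fix a frame on $U$, orthonormalize it for $g$, and put $\varphi=\theta/2\pi\in\T$. Fix also a smaller neighbourhood $U'\Subset U$.

Apply Lemma~\ref{l:nf} with $N=20$. After multiplication by a positive function, $\bar Y$ becomes
\[
(\pi\eps^2)^{-1}\partial_\varphi+R_\eps,
\]
where $R_\eps=X_0+O(\eps)$ is a smooth family of vector fields on $U$. The field $R_\eps$ has a hyperbolic closed orbit close to $\Gamma$, whose period $\tau(\eps)$ is smooth in $\eps$. Multiply by $\tau(\eps)$. Then apply a family of diffeomorphisms, close to the identity and supported near $\Gamma$, that takes this parametrized orbit to $\Gamma$. Finally, replace $\eps$ by $y=\tau(\eps)/\pi\eps^2$.

In the resulting coordinates $(x,\varphi,y)$, and for large $y$, a positive multiple of $G$ is
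\begin{equation}\label{eq:Z}
Z=R+y\,\partial_\varphi+E_0+E_1 .
\end{equation}
The field $E_0=E_0(x,y)$ is tangent to $U$, is $C^r$-small and vanishes on $\Gamma$. The remainder $E_1$ is $O(y^{-8})$ in the $C^r$ norm. The point $x$ is close to the base point in $M$. Moreover, for positive constants $c$ and $c_g$,
\begin{equation}\label{eq:size}
|d\alpha|=O(y^{1/2}),\qquad |d\alpha(\partial_\varphi,\partial_y)|\ge cy^{-3/2},\qquad h=c_g\sqrt y+O(1).
\end{equation}

\subsection{The invariant cylinder}\label{s:cyl}
For a large integer $k$, write $y=k+\beta+I$. To apply the compact theory, we treat $I$ as a coordinate on $\R/40\mathbb Z$. Choose a smooth periodic function $\psi$ with $\psi(I)=I$ for $|I|\le15$. Choose a cutoff $\chi(x,I)$, supported in the domain of our coordinates, that equals one on $U'\times\{|I|\le15\}$. On $M\times\T\times\R/40\mathbb Z$, consider
\[
Z_k=R+(k+\beta+\psi(I))\,\partial_\varphi+\chi\,(E_0+E_1),
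\]
and let $\Phi^t$ be its flow. On $U'\times\T\times\{|I|\le15\}$ this is the reparametrized geodesic flow.

Up to the rotation of $\varphi$ by $kt$, and uniformly for bounded $t$, the map $\Phi^t$ is $C^r$-close to the flow of $R+(\beta+\psi(I))\partial_\varphi$. In particular, $\Phi^1$ is $C^r$-close to a diffeomorphism that does not depend on $k$. For that diffeomorphism, the torus
\[
\Lambda_0=\Gamma\times\T\times\R/40\mathbb Z
\]
is normally hyperbolic, and tangent vectors to it grow at most linearly. Its strong stable and unstable fibres are those of $\Gamma$, with $(\varphi,I)$ constant.

The persistence theorem \cite[Theorem 4.1]{HPS}, with the regularity of the fibrations \cite{Fe}, gives a neighbourhood $\mathcal V$ of $\Lambda_0$ and a number $\lambda>0$, both independent of $k$ and $g$, such that the following hold.
\begin{itemize}
\item[(N1)] The largest $\Phi^1$-invariant subset of $\mathcal V$ is a torus $\Lambda$, which is $C^r$-close to $\Lambda_0$. By maximality, it is invariant under the flow.
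\item[(N2)] Through each $z\in\Lambda$ passes an open arc $W^s_\loc(z)$, $C^1$-close to the unperturbed one. It consists of the nearby points whose forward orbits follow that of $z$ at distance $O(e^{-\lambda t})$. These arcs form a $C^2$ fibration of a four-manifold $W^s_\loc(\Lambda)$.
\item[(N3)] For $t\ge1/2$ we have $\Phi^tW^s_\loc(z)\subset W^s_\loc(\Phi^tz)$. The differential $d\Phi^t$ is $O(e^{-\lambda t})$ along the fibres and $O(e^{\lambda t/2})$ on $TW^s_\loc(\Lambda)$.
\end{itemize}
The analogous statements hold for $W^u$. All these objects depend continuously on $g$, and are determined by $Z_k$ near $\Lambda_0$. We take $\mathcal V$ so small that its projection to $M$ lies in $U'$ and its closure misses a chosen point $x_*\in\Xi\cap B_0$.

Use tubular coordinates $(s,w)\in\T\times\R^2$ around $\Gamma$, with $R=\partial_s$ on $\Gamma$. Put $\A=\Lambda\cap\{s=0\}$, with coordinates $(\varphi,I)$, and let $F:\A\to\A$ be the return map.

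\begin{lem}\label{l:F}
In the $C^\ell$ norm,
\[
F(\varphi,I)=(\varphi+\beta+\psi(I),I)+O(k^{-3}).
\]
On $\A\cap\{|I|\le14\}$, the form $d\alpha$ is an area form and $F$ preserves $\oint\alpha$.
\end{lem}
\begin{proof}
Write $\Lambda$ as a graph $w=w(s,\varphi,I)$. Since $E_0$ vanishes on $\Gamma$, each orbit in $\Lambda$ satisfies
\[
dw/ds=(P+P')w+O(k^{-8}).
\]
Here $P(s)$ is the linearization of $R$ along $\Gamma$, and the matrix $P'$ is uniformly small. The exponential dichotomy of $P$ gives $\sup|w|=O(k^{-8})$. Interpolating with the $C^{2\ell}$ bound in (N1), we get $\|w\|_{C^\ell}=O(k^{-4})$.

On $\Lambda$ we therefore have $\dot s=1+O(k^{-4})$ and
\[
d\varphi/ds=k+\beta+\psi(I)+O(k^{-3}),\qquad dI/ds=O(k^{-8}),
\]
all in $C^\ell$. Integrating in the variables $(\varphi-ks,I)$ gives the first claim.

By \eqref{eq:size}, the value of $d\alpha$ on the coordinate vectors of $\A$ is $d\alpha(\partial_\varphi,\partial_y)+O(k^{1/2-4})$, which is nonzero. Finally, $F$ slides loops along orbits of the geodesic flow.
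\end{proof}

Area on $\A$ will always refer to $d\alpha$. By Lemma~\ref{l:F}, every essential curve in $\{|I|\le1\}$ meets its image. So (M) gives an invariant circle close to $\{I=0\}$, on which $F$ is minimal. Its orbit is an invariant torus $\mathcal T_k$ of the geodesic flow.

The coordinates in \eqref{eq:Z} do not depend on $k$. Hence, by (N1), the tori $\mathcal T_{k+j}$ with $|j|\le4$ all lie in the manifold $\Lambda$ of level $k$. We put
\[
C_j=\mathcal T_{k+j}\cap\A .
\]
This is a $C^1$ graph within $1/10$ of $\{I=j\}$, and $F$ is minimal on it. Orbits in $\Lambda$ that start between $C_{-4}$ and $C_4$ stay forever in the region where $Z_k=Z$. The same is true of the forward orbits of their local stable fibres, and of the backward orbits of their local unstable fibres.

\subsection{The scattering map}
Choose small discs $D^-,D^+\subset U'$ transverse to $\Xi$, shortly before and shortly after $x_*$. Choose a ball $B\subset B_0\cap U'$ around $x_*$ whose closure avoids these discs, the closure of the projection of $\mathcal V$, and the parts of $\Xi$ before $D^-$ and after $D^+$. Put
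\[
\Pi^\pm=D^\pm\times\T\times\R/40\mathbb Z,
\]
and let $\mathcal P:\Pi^-\to\Pi^+$ be the transition map of $\Phi^t$.

Continue $W^u_\loc(\Lambda)$ forward along $\Xi$ to $\Pi^-$, and continue $W^s_\loc(\Lambda)$ backward along $\Xi$ to $\Pi^+$. We obtain three-manifolds $W^\pm\subset\Pi^\pm$.

Define $C^2$ submersions $p^\pm:W^\pm\to\A$ as follows. Take the base point of the strong fibre through the given point, and flow it forward to $\A$ for a bounded, continuously chosen time. For $p^+$, choose this time so long that it carries $q\in W^+$ into $W^s_\loc(p^+q)$.

Along $\Xi$, the unperturbed unstable fibres are transverse to $W^s(\Lambda_0)$, and the stable fibres are transverse to $W^u(\Lambda_0)$. These conditions persist. So
\[
\mathcal H=W^-\cap\mathcal P^{-1}(W^+)
\]
is a graph over the torus $(\varphi,I)$. They also imply that $p^-$ and $p^+\circ\mathcal P$ are local diffeomorphisms on $\mathcal H$, since these maps collapse only the flow direction and the fibre direction.

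In the coordinates $(\varphi,I)$, both maps are homotopic to the identity and change $I$ by a small amount. They are therefore coverings of degree one, that is, diffeomorphisms onto $\A$. The \emph{scattering map} is
\[
S=p^+\circ\mathcal P\circ(p^-|_{\mathcal H})^{-1}:\A\to\A .
\]
It is a $C^2$ diffeomorphism, it depends continuously on $g$, and it changes $I$ by less than $1/10$.

\begin{lem}\label{l:exact}
The map $S$ preserves $\oint\alpha$ for loops in $\{|I|\le3\}$.
\end{lem}
\begin{proof}
Let $c\subset\mathcal H$ be the corresponding loop. Let $c^s\subset\Lambda$ be the loop formed by the base points of its stable fibres. For large $t$, the loops $\Phi^tc$ and $\Phi^tc^s$ bound an annulus made of arcs of fibres. By (N3), its area is $O(e^{-\lambda t/2})$. Stokes' theorem and the invariance of $\oint\alpha$ give $\oint_c\alpha=\oint_{c^s}\alpha$. The same argument applies in the past.
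\end{proof}

Thus $F$ and $S$ both preserve area, and both preserve the area lying below an essential curve.

Fix $k_0$ so large that all the above holds for $k\ge k_0$ and $g\in\mathscr U$.

\begin{de}
A \emph{barrier at level $k$} is a continuous graph in $\A\cap\{|I|\le2\}$ that is invariant under both $F$ and $S$.
\end{de}

\section{Transitions between the tori}\label{s:trans}

Put $\mathcal W_k=U'\times\T\times\{|I|<4\}$, an open subset of $\Sigma$. Let $W^s_\loc(\mathcal T_k)$ be the union of the local stable fibres of the points of $\mathcal T_k$.

\begin{prop}\label{p:trans}
Suppose that there is no barrier at level $k$, and let $k'=k\pm1$. Every open set $\mathcal B\subset\mathcal W_k$ that meets $W^s_\loc(\mathcal T_k)$ contains a point whose forward orbit stays in $\mathcal W_k$ and enters $W^s_\loc(\mathcal T_{k'})$.
\end{prop}
\begin{proof}
Let $\mathcal O$ be the open set of points reached from $\mathcal B$ by forward orbit segments contained in $\mathcal W_k$. Define
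\[
A=\{z\in\A\text{ strictly between }C_{-2}\text{ and }C_2:\ W^s_\loc(z)\cap\mathcal O\ne\emptyset\}.
\]
This set is open, and $F(A)\subset A$ by (N3). It meets $C_0$. Since $F$ is minimal on $C_0$, it contains $C_0$.

\smallskip
\emph{Claim: if $Q\subset A$ is compact and lies between $C_{-1}$ and $C_1$, then $SF^n(Q)\subset A$ for all large $n$.}

\smallskip
Suppose not. Then there are $z_j\to z\in Q$ and $n_j\to\infty$ with $SF^{n_j}z_j\notin A$. Let $q_j\in\mathcal H$ satisfy $p^-q_j=F^{n_j}z_j$. The point $q_j$ lies on the unstable fibre of $\Phi^{t_j}z_j$ for some $t_j\to\infty$. In particular, $\Phi^{-t_j}q_j\to z$.

Let $\sigma_j$ be an arc of the stable fibre through $q_j$, of fixed small length. These arcs are uniformly transverse to $W^u(\Lambda)$. Hence, after a bounded backward time, a shorter arc is tangent to a narrow cone field around the stable direction near $\Lambda$. This cone field is invariant under $\Phi^{-1}$, which expands its vectors by at least $e^\lambda$.

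Continue to iterate backward, cutting the arc at each step to a fixed size slightly larger than that of the local fibres. We obtain arcs $\sigma_j'\subset\Phi^{-t_j}\sigma_j$ through $\Phi^{-t_j}q_j$ that are uniformly Lipschitz graphs over the stable direction. Their images under $\Phi^t$ have diameter $O(e^{-\lambda t})$ for $0\le t\le t_j$, and they lie in $\mathcal W_k$.

By (N2), every limit of the arcs $\sigma_j'$ contains $W^s_\loc(z)$, which meets the open set $\mathcal O$. So $\sigma_j'$ meets $\mathcal O$ for large $j$, and then so does $\sigma_j$. The flow carries $\sigma_j$, inside $\mathcal W_k$, into $W^s_\loc(SF^{n_j}z_j)$. This is a contradiction, and the claim follows.

\smallskip
Since there is no barrier, Lemma~\ref{l:cross} in the Appendix now shows that $A$ meets both $C_1$ and $C_{-1}$. Thus some orbit starting in $\mathcal B$ stays in $\mathcal W_k$ and approaches an orbit of $\mathcal T_{k'}$ at the rate $e^{-\lambda t}$. By (N2) at level $k'$, it enters $W^s_\loc(\mathcal T_{k'})$.
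\end{proof}

\section{Removing the barriers}\label{s:bar}

\begin{prop}\label{p:dense}
For every $k\ge k_0$, the set $\mathscr G_k$ of metrics in $\mathscr U$ with no barrier at level $k$ is open. Every $g\in\mathscr U$ is a limit of metrics in $\mathscr G_k$ that have the same area form as $g$ and equal $g$ outside $B$.
\end{prop}

Openness follows from (B) and the Arzel\`a--Ascoli theorem, because a limit of barriers is a barrier. We turn to density, and fix $g$ and $k$.

\subsection{Variation of the scattering map}
Let $B'\Subset B$ be a fixed smaller ball around $x_*$. After our last adjustment of $\mathscr U$ and $k_0$, two further properties hold. First, every homoclinic geodesic starting on $\mathcal H\cap\{|I|\le3\}$ crosses $B'$. Second, by the locality in Lemma~\ref{l:nf}, changing the metric in $B'$ changes neither the coordinates nor $Z_k$ outside the region over $B$.

Let $\kappa_1,\dots,\kappa_n$ be trace-free symmetric forms on $\Delta$, supported in $B'$. Viewing them as endomorphisms, put
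\[
g_a=g\Big(\exp\Big(\sum a_i\kappa_i\Big)\,\cdot\,,\cdot\Big),\qquad a\in\R^n .
\]
These metrics have the same area form as $g$. For small $a$, they also have the same $\A$, $F$, $W^\pm$ and $p^\pm$. Only the transition map changes, and we denote it by $\mathcal P_a$. By the implicit function theorem, the scattering map $S_a(z)$ is $C^1$ in $(a,z)$.

\begin{lem}\label{l:sub}
Let $z_1,z_2,z_3$ be distinct points of $\A\cap\{|I|\le2\}$. The forms $\kappa_i$ can be chosen so that $a\mapsto(S_az_1,S_az_2,S_az_3)$ is a submersion at $a=0$.
\end{lem}
\begin{proof}
For $q\in\Pi^-$ with $|I|\le3$, let $\zeta_q$ be the geodesic segment from $q$ to $\mathcal P_a q$, and let $L(a,q)$ be its length. The first variation formula is
\[
dL=\mathcal P^*\alpha-\alpha+\sum_i W_i\,da_i,\qquad W_i=\frac12\int(\partial_{a_i}g_a)(\dot\zeta_q,\dot\zeta_q)\,dt,
\]
where $\mathcal P$ is viewed as a function of $(a,q)$. Take the exterior derivative and evaluate it at $a=0$. For $\xi\in T_q\Pi^-$, this gives
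\begin{equation}\label{eq:mel}
d\alpha(\partial_{a_i}\mathcal P,\,d\mathcal P\,\xi)=dW_i(\xi).
\end{equation}

Let $q_j\in\mathcal H$ satisfy $p^-q_j=z_j$, and write $\zeta_j=\zeta_{q_j}$. We claim that, as the perturbation $\kappa$ varies, the triple $(dW(q_1),dW(q_2),dW(q_3))$ takes all values. By duality and symmetry, it suffices to prove the following: for each nonzero $\xi\in T_{q_1}\Pi^-$, there is $\kappa$ such that $dW(\xi)\ne0$ and $W$ vanishes near $q_2$ and $q_3$.

The lifts of $\zeta_1,\zeta_2,\zeta_3$ are disjoint embedded arcs in $\{h>0\}$. An arc of a geodesic determines its lift, and reversal changes the sign of $h$. So no arc of $\zeta_1$ is shared with $\zeta_2$, with $\zeta_3$, or with another part of $\zeta_1$. The times at which $\zeta_1$ meets one of these curves therefore form a closed nowhere dense set. Choose an interval that avoids this set and on which $\zeta_1$ lies in $B'$.

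Let $\mathcal J$ be the solution of the linearized flow with initial value $\xi$. Since $\xi$ is not a multiple of $G$, Lemma~\ref{l:jac} gives a time $t_*$ in that interval at which $\pi_*\mathcal J$ is not parallel to $\dot\zeta_1$. Choose a trace-free form $\kappa'$ with $\kappa'(\dot\zeta_1,\dot\zeta_1)>0$ near $t_*$. Choose also a function $f$, supported near $\zeta_1(t_*)$ and vanishing on $\zeta_1$, such that $df(\pi_*\mathcal J)$ is nonnegative and is positive at $t_*$. For $\kappa=f\kappa'$ we get
\[
dW(\xi)=\frac12\int df(\pi_*\mathcal J)\,\kappa'(\dot\zeta_1,\dot\zeta_1)\,dt>0,
\]
while $W=0$ near $q_2$ and $q_3$. This proves the claim.

The form $d\alpha$ is symplectic on $\Pi^+$. By \eqref{eq:mel}, we can therefore prescribe the three vectors $\partial_a\mathcal P(q_j)$ arbitrarily. The point $S_az_j$ is the image under $p^+$ of the transverse intersection of $W^+$ with the curve $\mathcal P_a((p^-)^{-1}z_j)$. So $\partial_aS(z_j)$ is obtained by projecting $\partial_a\mathcal P(q_j)$ onto $TW^+$ along that curve, and then applying $dp^+$. Both maps are onto.
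\end{proof}

\subsection{Proof of Proposition~\ref{p:dense}}
Let $K$ be the compact set of triples $\mathbf z=(z_1,z_2,z_3)$ in $\A\cap\{|I|\le2\}$ with $\varphi(z_j)=j/3$. The conclusion of Lemma~\ref{l:sub} is an open condition on $\mathbf z$. So a single finite family $\kappa_1,\dots,\kappa_n$ works for all $\mathbf z\in K$. The $C^1$ map
\[
\Theta:\R^n\times\A^3\to\A^6,\qquad \Theta(a,\mathbf z)=(\mathbf z,S_az_1,S_az_2,S_az_3),
\]
is then a submersion near $\{0\}\times K$.

Let $E\subset K\times\A^3$ be the set of six-tuples that lie on a single $F$-invariant graph in $\{|I|\le2\}$. This set does not depend on $a$. By Lemma~\ref{l:thin} in the Appendix, its Hausdorff dimension is at most $5$. Since $\A^6$ has dimension $12$, the part of $\Theta^{-1}(E)$ with $a$ small has dimension at most
\[
5+(n+6-12)=n-1 .
\]
Its projection to $\R^n$ is therefore a null set.

If $g_a$ has a barrier, the three points of that barrier over $\varphi=j/3$ give an element $(a,\mathbf z)$ of $\Theta^{-1}(E)$. Hence $g_a\in\mathscr G_k$ for almost every small $a$. \qed

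\section{Construction of the geodesics: proof of Theorem~\ref{t:main}}\label{s:proof}

\begin{prop}\label{p:diff}
Every metric in $\bigcap_{k\ge k_0}\mathscr G_k$ is diffusive.
\end{prop}
\begin{proof}
Let $k(0),k(1),\ldots\ge k_0$ be integers with $|k(j+1)-k(j)|=1$. We construct open balls $\mathcal B_j\subset\Sigma$ with $\overline{\mathcal B}_{j+1}\subset\mathcal B_j$, and times $\tau_0=0$, $\tau_{j+1}\ge\tau_j+1$, such that:
\begin{itemize}
\item[(i)] the time-$\tau_j$ image of $\mathcal B_j$ under the flow of $Z$ lies in $\mathcal W_{k(j)}$ and meets $W^s_\loc(\mathcal T_{k(j)})$;
\item[(ii)] orbits starting in $\mathcal B_{j+1}$ stay in $\mathcal W_{k(j)}$ during $[\tau_j,\tau_{j+1}]$.
\end{itemize}
Take for $\mathcal B_0$ a small ball centred on $\mathcal T_{k(0)}$. Given $\mathcal B_j$, apply Proposition~\ref{p:trans} to the open set in (i). It gives a point of $\mathcal B_j$ whose orbit stays in $\mathcal W_{k(j)}$ after time $\tau_j$, and lies in $W^s_\loc(\mathcal T_{k(j+1)})$ at some late time $\tau_{j+1}$. Take for $\mathcal B_{j+1}$ a sufficiently small ball around this point.

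The balls have a common point. Its orbit lies in $\mathcal W_{k(j)}$ during $[\tau_j,\tau_{j+1}]$, for every $j$. By \eqref{eq:size}, on this interval
\[
h=c_g\sqrt{k(j)}+O(1).
\]
A unit of time for $Z$ corresponds to an arc length of order $h$, so the geodesic has infinite length.

Given $b_i\ge h_*:=c_g\sqrt{k_0}$, choose integers $m_i\ge k_0$ with $c_g\sqrt{m_i}=b_i+O(1)$. Let $k(\cdot)$ walk monotonically from each $m_i$ to $m_{i+1}$, taking one step up and one step back if they are equal. The resulting geodesic satisfies Definition~\ref{d:diff}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Since $fg$ has contact form $f\omega$, it follows from (R) that the metrics whose Reeb flow has a transverse homoclinic orbit form an open dense subset of $\mathscr M$. By Propositions \ref{p:dense} and \ref{p:diff}, each of them has a neighbourhood in which diffusive metrics are residual. Countably many such neighbourhoods cover this open dense set. This proves the first assertion.

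For the second, take $b_i=h_*+i$. For oscillating geodesics, take $b_{2i}=h_*$ and $b_{2i+1}=h_*+i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
The space in the statement is closed in $\mathscr M$, and all its elements have the same Reeb flow. The perturbations of Proposition~\ref{p:dense} stay in this space. So the preceding argument applies near each of its points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:metric}]
Take a geodesic with $h\to+\infty$. By \eqref{eq:G}, every smooth function $f$ on $M$ satisfies
\[
\frac d{dt}\Big(f(\zeta)+\frac1h\,df(J\dot\zeta)\Big)=O(1/h).
\]
Hence $f(\zeta(t+T))-f(\zeta(t))\to0$. Apply this to the coordinates of an embedding of $M$ in a Euclidean space, and use the uniform continuity of $d_{SR}$.
\end{proof}

\appendix
\section{Two lemmas on twist maps}

We keep the notation of Section~\ref{s:hom}.

\begin{lem}\label{l:cross}
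Let $A$ be an open subset of the region between $C_{-2}$ and $C_2$, with $C_0\subset A$ and $F(A)\subset A$. Suppose that, for every compact $Q\subset A$ lying between $C_{-1}$ and $C_1$, we have $SF^n(Q)\subset A$ for all large $n$. If $A$ misses $C_1$ or $C_{-1}$, then there is a barrier.
\end{lem}
\begin{proof}
Suppose that $A\cap C_1=\emptyset$; the other case is symmetric. We work in the closed annulus between $C_{-2}$ and $C_2$.

Let $\mathscr L$ be the family of essential simple closed $C^1$ curves in $A$ that lie strictly between $C_{-1}$ and $C_1$. For $c\in\mathscr L$, let $D(c)$ be the region below $c$, and put $D=\bigcup_cD(c)$. Any two curves of $\mathscr L$ lie below a third one, obtained by smoothing the upper frontier of their union and pushing it slightly upward. So the areas of the sets $D(c)$ approach the area of $D$.

We have $F(D)\subset D$, and both sets have the same area. Hence $\overline D$ is invariant. It is connected and contains $C_{-2}$. Let $O$ be the component of its complement that contains $C_2$. Then $O$ is an invariant annulus, equal to the interior of its closure. By (B), its frontier is an $F$-invariant Lipschitz graph $C\subset\overline D$, lying between $C_0$ and $C_1$. We show that $S(C)=C$.

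Suppose not. The curves $C$ and $S(C)$ enclose the same area, so $S(C)$ meets $O$. Since $C\subset\overline D$, there is a nonempty open set $N\subset D$, near $C$, with $S(N)\subset O$. Choose $c\in\mathscr L$ above $C_0$ such that $D\setminus D(c)$ has smaller area than $N$. Then $F^n(D(c))$ meets $N$ for every $n\ge0$.

For large $n$, the curve $c'=SF^n(c)$ lies in $A$. It lies above $C_{-1}$, because $S$ changes $I$ by less than $1/10$. It misses $C_1$ and encloses the same area as $c$, so it lies below $C_1$. Thus $c'\in\mathscr L$ and $D(c')\subset D$. But $D(c')$ contains $S(N\cap F^nD(c))$, which is a nonempty subset of $O$. This is a contradiction.
\end{proof}

\begin{lem}\label{l:thin}
Consider the six-tuples of points that lie on a single $F$-invariant graph in $\{|I|\le2\}$ and whose first three points have prescribed $\varphi$-coordinates. They form a set of Hausdorff dimension at most $5$.
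\end{lem}
\begin{proof}
We identify a graph with the function that defines it. By (B), all the graphs have a common Lipschitz constant.

\emph{Irrational rotation numbers.} Two graphs that intersect have the same rotation number. By (B), the graphs with irrational rotation number are therefore pairwise disjoint. For two of them, $C<C'$, the Lipschitz bound gives
\[
\|C'-C\|_\infty^2\le\mathrm{const}\int(C'-C)\,d\varphi .
\]
So they form a $\frac12$-H\"older family, parametrized by the real number $\int C\,d\varphi$. The corresponding tuples also depend in a Lipschitz way on three free angles. They can thus be covered by $O(\delta^{-2-3})$ balls of radius $\delta$, for every small $\delta$.

\emph{Rational rotation numbers.} Fix $p/q$. On the universal cover, put $\tilde F=F^q-(p,0)$. Suppose that two invariant graphs with rotation number $p/q$ satisfy $C(\varphi_0)<C'(\varphi_0)$. We claim that $\tilde F$ moves the lower point strictly to the left, and the upper point strictly to the right.

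Replacing the graphs by their minimum and maximum, we may assume that $C\le C'$. Let $u$ and $u'$ be the increasing homeomorphisms of $\R$ induced by $\tilde F$ on $C$ and $C'$. By the twist condition, a point between the graphs with abscissa $\varphi$ is sent to a point with abscissa in $[u(\varphi),u'(\varphi)]$. For the same reason, $u(\varphi_0)<u'(\varphi_0)$.

Suppose that $u(\varphi_0)\ge\varphi_0$, and choose a fixed point $\varphi_1>\varphi_0$ of $u'$. Then $\tilde F$ maps the compact region between the graphs over $[\varphi_0,\varphi_1]$ into itself. The image misses a neighbourhood of the corner $(\varphi_0,C'(\varphi_0))$, because $u'(\varphi_0)>\varphi_0$. This contradicts the preservation of area. So $u(\varphi_0)<\varphi_0$, and symmetrically $u'(\varphi_0)>\varphi_0$. The claim is proved.

By the claim, each vertical line meets the union of the graphs with rotation number $p/q$ in at most two points. This union is therefore contained in two Lipschitz graphs, namely their infimum and their supremum. The corresponding tuples have dimension at most $3$. There are countably many rationals, so the lemma follows.
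\end{proof}

\begin{thebibliography}{CDHR24}
\bibitem[Agr96]{Ag} A. Agrachev, \emph{Exponential mappings for contact sub-Riemannian structures}, J. Dynam. Control Systems 2 (1996).
\bibitem[ABB19]{ABB} A. Agrachev, D. Barilari, U. Boscain, \emph{A comprehensive introduction to sub-Riemannian geometry}, Cambridge Univ. Press, 2019.
\bibitem[Arn64]{Ar} V. I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. 5 (1964).
\bibitem[BK19]{BK} D. Barilari, M. Kohli, \emph{On sub-Riemannian geodesic curvature in dimension three}, arXiv preprint, October 2019.
\bibitem[BT99]{BT} S. Bolotin, D. Treschev, \emph{Unbounded growth of energy in nonautonomous Hamiltonian systems}, Nonlinearity 12 (1999).
\bibitem[CY04]{CY} C.-Q. Cheng, J. Yan, \emph{Existence of diffusion orbits in a priori unstable Hamiltonian systems}, J. Differential Geom. 67 (2004).
\bibitem[CT23]{CT} A. Clarke, D. Turaev, \emph{Arnold diffusion in multidimensional convex billiards}, Duke Math. J. 172 (2023), 1813--1878.
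\bibitem[CDHR24]{CDHR} V. Colin, P. Dehornoy, U. Hryniewicz, A. Rechtman, \emph{Generic properties of 3-dimensional Reeb flows: Birkhoff sections and entropy}, Comment. Math. Helv. 99 (2024); arXiv:2202.01506.
\bibitem[CHT18]{CHT18} Y. Colin de Verdi\`ere, L. Hillairet, E. Tr\'elat, \emph{Spectral asymptotics for sub-Riemannian Laplacians, I}, Duke Math. J. 167 (2018), 109--174.
\bibitem[CHT21]{CHT21} Y. Colin de Verdi\`ere, L. Hillairet, E. Tr\'elat, \emph{Spiraling of sub-Riemannian geodesics around the Reeb flow in the 3D contact case}, arXiv:2102.12741.
\bibitem[DLS00]{DLS00} A. Delshams, R. de la Llave, T. M. Seara, \emph{A geometric approach to the existence of orbits with unbounded energy in generic periodic perturbations by a potential of generic geodesic flows of $\T^2$}, Comm. Math. Phys. 209 (2000).
\bibitem[DLS08]{DLS08} A. Delshams, R. de la Llave, T. M. Seara, \emph{Geometric properties of the scattering map of a normally hyperbolic invariant manifold}, Adv. Math. 217 (2008).
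\bibitem[Fen77]{Fe} N. Fenichel, \emph{Asymptotic stability with rate conditions, I and II}, Indiana Univ. Math. J. 23 (1974) and 26 (1977).
\bibitem[GT17]{GT} V. Gelfreich, D. Turaev, \emph{Arnold diffusion in a priori chaotic symplectic maps}, Comm. Math. Phys. 353 (2017); arXiv:1406.2945.
\bibitem[GLS20]{GLS} M. Gidea, R. de la Llave, T. M. Seara, \emph{A general mechanism of diffusion in Hamiltonian systems: qualitative results}, Comm. Pure Appl. Math. 73 (2020).
\bibitem[Her83]{He} M. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, vol.\ 1}, with an appendix by A. Fathi, Ast\'erisque 103--104 (1983).
\bibitem[HPS77]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem[Kat80]{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).
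\bibitem[Kru62]{Kr} M. Kruskal, \emph{Asymptotic theory of Hamiltonian and other systems with all solutions nearly periodic}, J. Math. Phys. 3 (1962).
\bibitem[LeC07]{LC} P. Le Calvez, \emph{Drift orbits for families of twist maps of the annulus}, Ergodic Theory Dynam. Systems 27 (2007).
\bibitem[LY12]{LY} Z. Lian, L.-S. Young, \emph{Lyapunov exponents, periodic orbits, and horseshoes for semiflows on Hilbert spaces}, J. Amer. Math. Soc. 25 (2012).
\bibitem[LP17]{LP} A. Luque, D. Peralta-Salas, \emph{Arnold diffusion of charged particles in ABC magnetic fields}, J. Nonlinear Sci. 27 (2017); arXiv:1509.04141.
\bibitem[Mel84]{Me} R. Melrose, \emph{The wave equation for a hypoelliptic operator with symplectic characteristics of codimension two}, J. Analyse Math. 44 (1984/85), 134--182.
\bibitem[Moe02]{Mo} R. Moeckel, \emph{Generic drift on Cantor sets of annuli}, Contemp. Math. 292 (2002).
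\bibitem[Mos62]{Mos} J. Moser, \emph{On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962).
\end{thebibliography}

\end{document}
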